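\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}

\def\C{\mathbf{C}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}}
\def\bfk{\mathbf{k}}
\def\K{\mathbb{K}}
\def\PP{\mathbb{P}}
\def\A{\mathbb{A}}
\def\m{\mathfrak{m}}
\def\OO{\mathcal{O}}
\def\U{\mathcal{U}}
\def\BB{\mathbf{B}}
\def\sV{\mathsf{V}}
\def\sW{\mathsf{W}}
\def\Hy{\mathsf{Hyp}}
\def\Aut{\mathsf{Aut}}
\def\Bir{\mathsf{Bir}}
\def\SL{\mathsf{SL}}
\def\ord{\mathrm{ord}}
\def\dv{\mathrm{div}}
\numberwithin{equation}{section}

\begin{document}

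\title[A $p$-curvature theorem for birational groups]
{A $p$-curvature theorem for groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize, in all dimensions, the finitely generated groups of birational transformations that come from algebraic groups. In characteristic zero, such a group is conjugate into an algebraic group of automorphisms if and only if it is pseudo-regularizable and its reductions modulo primes are finite. This is a non-linear analogue, for discrete groups, of Grothendieck's $p$-curvature conjecture. It follows that a birational action of a group with Property (FW) is either algebraic, or remains infinite modulo almost every prime.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Birational transformations and algebraic groups}
Let $X$ be an irreducible projective variety of dimension $d$ over an algebraically closed field $\bfk$ of characteristic $0$. Fix a very ample divisor $H$. The degree of $g\in\Bir(X)$ is the intersection number
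\[
\deg(g)=g^*H\cdot H^{d-1}.
\]

\begin{defi}
A subgroup $\Gamma$ of $\Bir(X)$ is {\bf bounded} if $\deg$ is bounded on $\Gamma$. A transformation is bounded if it generates a bounded group.
\end{defi}

By Weil's regularization theorem \cite{We}, $\Gamma$ is bounded exactly when it is conjugate to a group of automorphisms of a projective variety $Y$ with a finite index subgroup in $\Aut(Y)^0$. Bounded actions are thus the ones governed by algebraic groups. A basic problem in the Zimmer program for birational transformations is to recognize them.

\subsection{Property (FW) and pseudo-regularization}
Assume $X$ normal. The group $\Bir(X)$ permutes the divisorial valuations of $\bfk(X)$. Let $\Hy(X)$ be the set of those given by prime divisors of $X$. Following Cantat and Cornulier \cite{CC}, we say that $\Gamma$ {\bf transfixes} $\Hy(X)$ if it preserves a set of valuations that differs from $\Hy(X)$ by finitely many elements. By \cite[\S 5.3]{CC}, this holds if and only if $\Gamma$ is {\bf pseudo-regularizable}: in a suitable model, it acts on a dense open set $\U$ by isomorphisms in codimension $1$. The condition is automatic for groups of automorphisms of arbitrary varieties. It is also automatic for groups with Property (FW), in particular for Kazhdan groups; these are even regularizable \cite{Co,LU}.

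When $d=2$, groups with Property (FW) are bounded \cite[Theorem B]{CC}, and so are all irreducible higher rank lattices \cite{Zh}. This fails from dimension $3$ on, as the monomial action of $\SL_3(\Z)$ shows, and Caprace and Kassabov \cite{CK} found further Kazhdan groups among polynomial automorphisms. The positive results of Cantat and Xie \cite{CX} concern arithmetic groups whose rank is large compared with $d$. We give a criterion with no restriction on the group or on the dimension.

\subsection{Reduction modulo primes}
Let $\Gamma\subset\Bir(X)$ be finitely generated. Choose a finitely generated ring $R\subset\bfk$ and a flat projective model of $X$ over $R$ with geometrically integral fibers, such that the generators of $\Gamma$ and their inverses induce birational maps of every fiber. Each maximal ideal $\m$ of $R$ gives a homomorphism $\Gamma\to\Bir(X_\m)$, where $X_\m$ is a variety over the finite field $R/\m$. Its image $\Gamma_\m$ is the {\bf reduction} of $\Gamma$ modulo $\m$.

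\begin{thmA}
Let $X$ be a normal projective variety over an algebraically closed field of characteristic $0$, and let $\Gamma$ be a finitely generated subgroup of $\Bir(X)$. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is bounded.
\item $\Gamma$ transfixes $\Hy(X)$, and $\Gamma_\m$ is finite for every maximal ideal $\m$.
\item $\Gamma$ transfixes $\Hy(X)$, and $\Gamma_\m$ is finite for a Zariski dense set of maximal ideals $\m$.
\end{enumerate}
\end{thmA}

For instance, a finitely generated group of polynomial automorphisms of $\A^d_\Q$ that becomes finite modulo infinitely many primes lies in an algebraic subgroup of $\Aut(\A^d)$.

\begin{eg}\label{eg:gamma}
The transfixing hypothesis is necessary, even for cyclic groups. The $n$-th iterate of
\[
f(x,y)=\Big(x+1,\ \frac{x+1/2}{x}\,y\Big)
\]
multiplies $y$ by $\prod_{j=0}^{n-1}(x+j+1/2)/(x+j)$. Hence $f$ is unbounded, while $f^p$ is the identity modulo every odd prime $p$.
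\end{eg}

\begin{rem}
Grothendieck's conjecture predicts that a linear differential equation whose $p$-curvatures vanish for almost all $p$ has algebraic solutions (see \cite{Ka}). For a linear difference equation, the $p$-curvature is an iterate modulo $p$ of the associated transformation. The conjecture then fails, because of equations like Example~\ref{eg:gamma} (see \cite{vdPS}); for $q$-difference equations it is a theorem of Di Vizio \cite{DV}. Theorem~A allows non-linear transformations and arbitrary groups, and identifies the commensurating action of \cite{CC} as the only obstruction. It does not contain Di Vizio's theorem, in which poles are allowed.
\end{rem}

\subsection{Applications}
We say that a property holds for {\bf almost every} $\m$ if it holds on a dense open subset of $\mathrm{Spec}(R)$.

\begin{thmB}
Let $\Gamma\subset\Bir(X)$ be a finitely generated group with Property {\rm(FW)}, in characteristic $0$. Either $\Gamma$ is bounded, or $\Gamma_\m$ is infinite for almost every~$\m$. If $\Gamma$ is a lattice in a simple Lie group of rank $\geq2$ with finite center, then in the second case $\Gamma\to\Gamma_\m$ has finite kernel for almost every $\m$.
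\end{thmB}

This follows at once from Theorem~A, from \cite{CC}, and from Margulis' normal subgroup theorem. It does not classify the unbounded actions. It reduces their non-existence to a finiteness statement over finite fields (see Section~\ref{par:open}).

\begin{cor}\label{cor:closed}
Let $\U$ and $S$ be varieties in characteristic $0$. Let $g_{1,s},\dots,g_{r,s}$ be algebraic families of automorphisms of $\U$ parametrized by $s\in S$. The set of $s$ for which $\langle g_{1,s},\dots,g_{r,s}\rangle$ is bounded is Zariski closed.
\end{cor}

When $r=1$ and $\U$ is affine, this concerns the set of locally finite automorphisms, studied in \cite{FK}.

\subsection{Strategy}
We encode the group $\Gamma$ by one transformation which is allowed to act non-trivially on the ground field (Section~\ref{par:groups}). For such a transformation, finite reductions force subexponential growth of degrees; this step adapts Xie's recursive inequalities \cite{Xie} (Section~\ref{par:twisted}). Averaging then gives an almost invariant polarization. We show that the Mori fiber spaces which almost minimize its Sarkisov degree generate an exactly invariant fibration, and that the transformation is a pseudo-automorphism of a projective model of the generic fiber (Sections~\ref{par:bounded} and~\ref{par:fibration}). This relies on Birkar's boundedness theorems, and the induction in Section~\ref{par:bounded} follows the pattern used for Calabi--Yau pairs in \cite{BDCS,Bi3}. Finally, we climb the resulting tower of fibrations (Section~\ref{par:polarized}). At each step, reduction modulo primes controls the periodic divisors of the base, and the transfixing property controls the others.

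\section{Twisted transformations}\label{par:twisted}

\subsection{Definitions}
Let $\bfk$ be algebraically closed, $\sigma$ an automorphism of $\bfk$, and $\K=\bfk(X)$. A {\bf model} of $\K$ is a normal projective variety with function field $\K$. We identify a Cartier divisor on a model with its pull-backs to higher models.

A {\bf twisted transformation} is an automorphism $f$ of the field $\K$ that induces $\sigma$ on $\bfk$. It transports models, divisors and valuations, and preserves intersection numbers. Put $H_n=f^n(H)$; this is a big and base point free divisor on some model. We say that $f$ is
\begin{itemize}
\item {\bf bounded} if the sequence $\deg(f^n):=H_n\cdot H^{d-1}$, $n\geq0$, is bounded;
\item {\bf polarized} if it induces a $\sigma$-semilinear automorphism of some model and preserves the numerical class of an ample divisor on it;
\item {\bf periodic} if every element of $\K$ has a finite orbit.
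\end{itemize}
If an iterate of $f$ is polarized, then $f$ is bounded. Transfixing is defined as before, and does not depend on the model.

\subsection{Reductions}\label{par:red}
Suppose that $(\bfk,\sigma)$ is an ultraproduct of algebraically closed fields $\bfk_s$ equipped with automorphisms $\sigma_s$. Finitely many varieties, divisors and rational maps over $\bfk$ are defined over a finitely generated ring, which maps to $\bfk_s$ for almost all $s$. So they have reductions over $\bfk_s$. By spreading out, any finite list of algebraic identities, intersection numbers, orders of vanishing, and properties such as smoothness or geometric integrality is preserved for almost all $s$. In particular $f$ has reductions $f_s$, which are $\sigma_s$-twisted.

We say that $f$ is {\bf residually periodic} if $f_s$ is periodic for almost all $s$. This property passes to iterates, and to invariant subfields of $\K$ containing $\bfk$.

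\begin{thmC}
Assume that $\bfk$ has characteristic $0$. If $f$ is a residually periodic twisted transformation that transfixes $\Hy(X)$, then an iterate of $f$ is polarized.
\end{thmC}

\subsection{Growth of degrees}
We use two inequalities for nef classes on a variety of dimension $d$, valid in every characteristic. Siu's criterion says that $P-Q$ is big if $P^d>d\,P^{d-1}\cdot Q$ (see \cite[2.2.15]{La}). The reverse Khovanskii--Teissier inequality \cite{JL} says that
\begin{equation}\label{eq:rkt}
(A^d)\,(P^j\cdot Q^{d-j})\leq \binom dj\,(P^j\cdot A^{d-j})\,(A^j\cdot Q^{d-j}).
\end{equation}
For $\sigma=\mathrm{id}$, the next lemma follows from Xie's semicontinuity theorem \cite{Xie}. His argument also works in the twisted case.

\begin{lem}\label{lem:growth}
If $f$ is residually periodic, then $\log\deg(f^n)=o(|n|)$ as $n\to\pm\infty$.
\end{lem}

\begin{proof}
By \eqref{eq:rkt}, the limits $l_j=\lim_{n\to+\infty}\frac1n\log(H_n^j\cdot H_0^{d-j})$ exist. They are non-negative, $l_0=l_d=0$, and the differences $\chi_j=l_j-l_{j-1}$ are non-increasing by the Khovanskii--Teissier inequalities. The exponential growth rates of $\deg(f^n)$ and $\deg(f^{-n})$ are $l_1$ and $l_{d-1}$, so it suffices to prove $\chi_1=0$.

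Assume $\chi_1>0$, and let $i<d$ be the last index with $\chi_i=\chi_1$. For large $m$, put $c=\exp(m(\chi_i+\chi_{i+1}))$ and $P=H_{2m}+cH_0$. Then
\[
P^d\geq c^{d-i}\exp(2ml_i+o(m)).
\]
Inequality \eqref{eq:rkt}, applied on a general member of $|H_m|$ with $A=H_m$, gives
\[
H_{2m}^j\cdot H_0^{d-1-j}\cdot H_m\leq\exp(m(l_j+l_{j+1})+o(m)).
\]
The quantity $l_j+l_{j+1}-j(\chi_i+\chi_{i+1})$ is maximal for $j=i$. Therefore
\[
P^d/(P^{d-1}\cdot H_m)\geq\exp(m\chi_1+o(m)).
\]
Fix $\eta>0$ with $2\eta<\min(\chi_1,\chi_1-\chi_{i+1})$, and set $\rho=\exp(m(\chi_1-\eta))>1$. For $m$ large,
\[
P^d>2d\rho\,P^{d-1}\cdot H_m,\qquad c\leq\rho^2,\qquad \deg(f^m)\geq\rho\,H^d .
\]
Fix such an $m$. The same inequalities hold for almost all $f_s$. By Siu's criterion, the class $H_{2m}+\rho^2H_0-2\rho H_m$ is big in the reduction. Apply $f_s^{nm}$ to it and intersect with $H_0^{d-1}$. The numbers $a_n=\deg(f_s^{nm})$ satisfy
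\[
a_{n+2}-\rho a_{n+1}\geq\rho\,(a_{n+1}-\rho a_n),\qquad a_1\geq\rho a_0 .
\]
Thus $a_n\geq\rho^na_0$, and $f_s$ is not periodic. This is a contradiction.
\end{proof}

\section{Bounded models}\label{par:bounded}

This section involves no dynamics. The ground field is algebraically closed of characteristic $0$, and divisors have rational coefficients.

\subsection{Pairs and the minimal model program}
A {\bf mobile divisor} $M$ is a big and semi-ample divisor on some model, taken up to $\Q$-linear equivalence. Its trace on a model $V$ is denoted $M_V$. We consider generalized pairs $(V,B+M)$, where $B\geq0$ and $K_V+B+M_V$ is $\Q$-Cartier. If $\pi\colon W\to V$ is a resolution on which $M$ is defined, write
\[
K_W+B_W+M=\pi^*(K_V+B+M_V).
\]
We call $B_W$ the crepant boundary. The log discrepancy $a(E)$ of a prime divisor $E\subset W$ is $1$ minus its coefficient in $B_W$. The pair is $\epsilon$-lc if $a(E)\geq\epsilon$ for all $E$ and $W$. The same definitions apply to sub-pairs, where $B$ need not be effective.

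If $\epsilon<1$, replacing $M$ by a general member of its class with small coefficients turns an $\epsilon$-lc pair into an ordinary $\epsilon$-lc pair with big boundary. So the minimal model program is available \cite{BCHM}: when $K+B+M$ is pseudo-effective it produces a model on which this divisor is semi-ample, and otherwise it produces a Mori fiber space.

Let $h\colon V\to Z$ be a contraction with $K_V+B+M_V\sim_\Q h^*D$. On each model of $Z$, the {\bf discriminant} $\Delta=\sum\Delta_T\,T$ is defined by
\begin{equation}\label{eq:disc}
1-\Delta_T=\inf_E\ a(E)/\ord_E(h^*T),
\end{equation}
where $E$ runs over the divisors that dominate $T$, in all models of $V$. We use the following results. In (R2), (R3) and (R4), $(V,P)$ is an ordinary $\epsilon$-lc pair of dimension at most $e$.

\begin{enumerate}
\item[(R1)] (Filipazzi \cite{Fi}.) If the pair $(V,B+M)$ is projective and klt, then on all sufficiently high models of $Z$ one has $D\sim_\Q K+\Delta+M'$, where $M'$ is nef and compatible with pull-back.
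\item[(R2)] (Birkar \cite{Bi3}.) If $h\colon V\to Z$ is a contraction, $K_V+P\sim_\Q h^*D$, and $-K_V$ is big over $Z$, then the coefficients of the discriminant are at most $1-\epsilon'$. Here $\epsilon'>0$ depends only on $(e,\epsilon)$.
\item[(R3)] (Birkar \cite{Bi2}.) Suppose in addition that $V$ is projective, and that $A$ is very ample on $Z$, with $A^{\dim Z}\leq r$ and $A-D$ ample. Then $V$ has a very ample divisor $A_1$ such that the degrees of $V$ and of $h^*A$ with respect to $A_1$ are bounded in terms of $(e,r,\epsilon)$. (The bound for $h^*A$ is the log boundedness statement of \cite{Bi2}, applied after adding to $P$ half a general member of $|h^*A|$.)
\item[(R4)] (Birkar \cite[Theorem 1.8]{Bi1}.) If $V$ is projective and $\Q$-factorial, $A_1$ is very ample of degree at most $r$, and $A_1-P$ is pseudo-effective, then $(V,(1+s)P)$ is log canonical for some $s>0$ depending only on $(e,r,\epsilon)$.
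\end{enumerate}

\begin{lem}\label{lem:contract}
Let $(W,\Sigma+M)$ be a log smooth $\epsilon$-lc pair, with $M$ defined on $W$, and let $h\colon W\to Z$ be a contraction. Let $N\geq0$ satisfy
\[
K_W+\Sigma+M-N\sim_\Q h^*D\quad\text{and}\quad h_*\OO(\lfloor mN\rfloor)=\OO_Z\ \text{ for all }m\geq0 .
\]
Then there is a birational contraction $W\dashrightarrow V$ over $Z$, with $V$ $\Q$-factorial and projective over $Z$, such that $K_V+\Sigma_V+M_V\sim_\Q h^*D$. The pair $(V,\Sigma_V+M)$ has the same log discrepancies as the sub-pair $(W,\Sigma-N+M)$.
\end{lem}

\begin{proof}
Let $V$ be a minimal model over $Z$. Then $N_V$ is semi-ample over $Z$, and the direct image of $\OO(mN_V)$ is $\OO_Z$ for all divisible $m$. Hence $N_V=0$. The two pairs are crepant because both log canonical divisors are pull-backs of $D$.
\end{proof}

\subsection{Moving curves}
Let $Y$ be smooth and projective. A {\bf moving curve} $C$ is an irreducible covering family of non-constant maps from smooth projective curves to $Y$, whose general member avoids any given closed subset of codimension $\geq2$. It lifts to every higher model, where it misses the exceptional divisors. It has non-negative degree on pseudo-effective classes. Any rational map from $Y$ to a projective variety is defined along its general member.

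A finite set $\mathcal C$ of moving curves is {\bf negative} if, for every dominant rational map from $Y$ to a smooth projective variety $Z$ of positive dimension, there is $C\in\mathcal C$ with $K_Z\cdot C<0$.

Given $\epsilon$ and a divisor $B$ on $Y$, we define a divisor $\BB_V$ on every model $V$. It is the strict transform of $B$, plus $1-\epsilon$ times the sum of the prime divisors of $V$ that are exceptional over $Y$.

\begin{pro}\label{pro:bounded}
For every $e\geq0$ and every rational $\epsilon\in(0,1)$ there are $\delta,\epsilon^\sharp,r>0$ with the following property. Let $Y$ be smooth and projective of dimension $e$. Let $B$ be a simple normal crossing divisor with coefficients in $[0,1-\epsilon]$, and $M$ a mobile divisor defined on $Y$. Assume that $K_Y+B+M$ is pseudo-effective and has degree at most $\delta$ on each member of a negative set $\mathcal C$.

Then there are a $\Q$-factorial model $V$, a divisor $B'\geq\BB_V$ and a very ample divisor $A$ on $V$ such that $(V,B'+M)$ is $\epsilon^\sharp$-lc, $A^e\leq r$, and $A-(K_V+B'+M_V)$ is ample.
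\end{pro}

\begin{proof}
We argue by induction on $e$, the case $e=0$ being empty. The proof imposes finitely many upper bounds on $\delta\leq1/2$, all depending only on $(e,\epsilon)$.

\smallskip
{\bf Step 1.--} Some $C\in\mathcal C$ has $K_Y\cdot C\leq-1$, and then $(B+M)\cdot C\geq1$. Let $\tau$ be the least number for which $K_Y+\tau(B+M)$ is pseudo-effective. It is rational \cite{BCHM}, and intersecting with $C$ gives $1-\delta\leq\tau\leq1$. Let $Y_0$ be a minimal model for $K_Y+\tau(B+M)$, and $Y_0\to Z_0$ the contraction defined by this divisor. Since the divisor is not big, $\dim Z_0<e$.

Let $W$ be a log resolution of $(Y,B)$ dominating $Y_0$, and $\Theta^0$ the crepant boundary of the pair on $Y_0$. Then
\[
\tau\BB_W=\Theta^0+N_W ,
\]
where $N_W$ is effective and exceptional over $Y_0$. On a higher log resolution $W'$, the divisor $N_{W'}$ dominates the pull-back of $N_W$. Both facts use that, over a normal crossing pair with coefficients at most $b<1$, exceptional divisors have crepant coefficient at most $b$.

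Let $\Delta^0$ and $M'$ be given by (R1) for $Y_0\to Z_0$. We write $g$ for the map from $W$ to any model of $Z_0$ that it dominates.

\smallskip
{\bf Step 2.--} For a prime divisor $T$ on a smooth model of $Z_0$, set
\[
n_T=\min_E\frac{\ord_E(N_W)}{\ord_E(g^*T)},\qquad b_T=\Delta^0_T+n_T ,
\]
where $E$ runs over the divisors of $W$ dominating $T$. By Step 1, $n_T$ does not depend on $W$. We claim that
\begin{equation}\label{eq:bT}
0\leq b_T\leq1-\epsilon'
\end{equation}
for a rational $\epsilon'>0$ depending only on $(e,\epsilon)$.

Indeed, $b_T$ is the coefficient of $T$ in the discriminant of $\Theta^0+n_Tg^*T$. A divisor $E$ realizing the minimum has non-negative coefficient in this sub-boundary, so $b_T\geq0$. For the upper bound, work over a small neighborhood of the generic point of $T$. There, $N_W-n_Tg^*T$ is effective and does not contain $E$, and its horizontal part is exceptional over $Y_0$. Lemma~\ref{lem:contract} applies to it, with $\Sigma=\tau\BB_W$ and mobile part $\tau M$. We get an $\epsilon$-lc pair with discriminant $b_T\,T$, whose anticanonical divisor is relatively big because $M$ is big. Replacing $M$ by a general member can only increase the discriminant, so (R2) gives the claim.

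\smallskip
{\bf Step 3.--} Choose a smooth model $Z$ of $Z_0$ such that
\begin{itemize}
\item (R1) holds on $Z$ and on all higher models;
\item every prime divisor of $Y$ dominates either $Z$ or a divisor of $Z$;
\item $\Delta=\sum_{T\subset Z}b_T\,T$ has simple normal crossings.
\end{itemize}
For the second condition, note that only finitely many divisors of $Y$ violate it on a given model, and that they induce divisorial valuations of $\bfk(Z_0)$. For the third, take a log resolution of the support of $\Delta$.

The members of $\mathcal C$ that are not contracted give moving curves on $Z$, and these form a negative set. The class $K_Z+\Delta+M'$ is pseudo-effective. Moreover, $N_W-g^*(\sum n_TT)$ is effective away from components that are exceptional over $Y$. Therefore
\[
(K_Z+\Delta+M')\cdot C\leq(K_Y+\tau(B+M))\cdot C\leq\delta\qquad(C\in\mathcal C).
\]
Let $J$ be an ample $\Q$-divisor on $Z$ of degree at most $\delta$ on these curves. If $\delta$ is small, the induction hypothesis applies to $(Z,\Delta+(M'+J))$ and $\epsilon'$. It gives a model $\bar Z$, a boundary $\bar\Delta$ and a very ample divisor $\bar A$ of bounded degree. The pair $(\bar Z,\bar\Delta+(M'+J))$ is $\epsilon_1$-lc, for some $\epsilon_1\leq\epsilon$ depending only on $(e,\epsilon)$. If $\bar D$ denotes its log canonical divisor, $\bar A-\bar D$ is ample. By \eqref{eq:bT},
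\begin{equation}\label{eq:lift}
\bar\Delta_T\geq b_T\quad\text{for every prime divisor $T$ of $\bar Z$.}
\end{equation}

\smallskip
{\bf Step 4.--} Let $\Delta^+$ be the crepant boundary of this pair on a common resolution of $Z$ and $\bar Z$. On a sufficiently high log resolution $W$, with its morphism $h\colon W\to\bar Z$, put
\[
\Theta=\Theta^0+g^*(\Delta^+-\Delta^0),\qquad M_1=\tau M+g^*J .
\]
Then $K_W+\Theta+M_1\sim_\Q h^*\bar D$. On every high model, the discriminant of this sub-pair is the crepant boundary of the pair on $\bar Z$. By \eqref{eq:disc}, vertical divisors have log discrepancy at least $\epsilon_1$. Horizontal divisors have the same log discrepancies as on $Y_0$. So the coefficients of $\Sigma=\max(\Theta,\tau\BB_W)$ lie in $[0,1-\epsilon_1]$.

The effective divisor $N=\Sigma-\Theta$ has the same horizontal part as $N_W$. By \eqref{eq:lift}, each prime divisor of $\bar Z$ is dominated by a divisor of $W$ that does not occur in $N$. Thus $h_*\OO(\lfloor mN\rfloor)=\OO_{\bar Z}$. Lemma~\ref{lem:contract} gives a $\Q$-factorial model $h\colon V\to\bar Z$. Adding general members of $\tau M$ and $g^*J$ to $\Sigma_V$, we obtain an ordinary $\epsilon_1$-lc pair $(V,P)$ with $P$ big and $K_V+P\sim_\Q h^*\bar D$.

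\smallskip
{\bf Step 5.--} Let $A_1$ be given by (R3). By the cone theorem, $K_V+2eA_1$ is nef. So $P\equiv h^*\bar D-K_V$ has bounded degree, and a bounded multiple of $A_1$ minus $P$ is pseudo-effective. By (R4), $(V,(1+s)P)$ is log canonical, with $s>0$ depending only on $(e,\epsilon)$. If $\delta$ is small then $1/\tau\leq1+s/2$, and $(V,P/\tau)$ is $(\epsilon_1/2)$-lc.

The divisor $P/\tau$ is the sum of a general member of $M$ and of a divisor $B'\geq\BB_V$. Finally,
\[
K_V+P/\tau\equiv\tau^{-1}h^*\bar D-(\tau^{-1}-1)K_V ,
\]
so $A=(2e+3)(A_1+h^*\bar A)$ has the required properties.
\end{proof}

\subsection{Counting divisors}\label{par:count}
Let $M$ be a mobile divisor such that $K+M$ is big on the smooth models where $M$ is defined. Let $S(M)$ be the following set of divisorial valuations. Given $E$, take such a model $W$ on which $E$ is a divisor; then $E\in S(M)$ if some effective divisor $\Q$-linearly equivalent to $K_W+M$ does not contain $E$. This does not depend on $W$. If $M-M_0$ is semi-ample, then $S(M_0)\subset S(M)$.

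Let $F$ be a minimal model of $(W,M)$. On a higher model, $K+M$ is the sum of the pull-back of a semi-ample divisor of $F$ and of an effective divisor whose components are exactly the divisors exceptional over $F$. Therefore
\begin{equation}\label{eq:SM}
S(M)=\Hy(F).
\end{equation}

\begin{cor}\label{cor:count}
For every $d$ there are $\delta>0$ and an integer $\rho$ with the following property. Let $Y$ be smooth and projective, of dimension at most $d$. Let $M_0$ and $M$ be mobile divisors on $Y$, with $M-M_0$ semi-ample and $K_Y+M_0$ big. If $K_Y+M$ has degree at most $\delta$ on each member of a negative set, then
\[
|S(M)\smallsetminus S(M_0)|\leq\rho .
\]
\end{cor}

\begin{proof}
Apply Proposition~\ref{pro:bounded} with $B=0$ and $\epsilon=1/2$. Sections of multiples of $K_W+M$ push forward to sections of multiples of $K_V+M_V$. So every $E\in S(M)$ has log discrepancy at most $1$ for $(V,M)$, hence also for $(V,B'+M)$.

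Replace $M$ by a general member. Let $\hat V\to V$ be a $\Q$-factorial model extracting exactly the exceptional divisors of log discrepancy at most $1$ (see \cite{BCHM}). Its crepant boundary is effective and $\epsilon^\sharp$-lc. By (R3), applied to the birational contraction $\hat V\to V$, the varieties $\hat V$ form a bounded family. Let $\rho$ bound their Picard numbers.

We have $S(M_0)\subset S(M)\subset\Hy(\hat V)$. By \eqref{eq:SM}, the elements of $\Hy(\hat V)\smallsetminus S(M_0)$ are the exceptional divisors of a birational contraction. They are numerically independent, so there are at most $\rho$ of them.
\end{proof}

\section{Invariant fibrations}\label{par:fibration}

\begin{pro}\label{pro:fibration}
Let $f$ be a twisted transformation of $\K=\bfk(X)$, in characteristic $0$. Assume that $X$ is uniruled and $\log\deg(f^n)=o(|n|)$. Then there are an $f$-invariant subfield $\bfk\subset\K_1\subsetneq\K$, algebraically closed in $\K$, and a normal projective variety $F$ over $\K_1$ with function field $\K$, such that
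\begin{enumerate}
\item $f$ preserves $\Hy(F)$;
\item a resolution of $F$ has trivial Albanese variety.
\end{enumerate}
\end{pro}

\subsection{Mori fiber spaces}
Let $\varphi\colon V\to Z_\varphi$ be a Mori fiber space, where $V$ is a $\Q$-factorial terminal model of $\K$. Its general fiber is a terminal Fano variety. Such varieties are bounded \cite{Bi1}, so $-mK$ is very ample on this fiber for some $m$ depending only on $d$. Let $C_\varphi$ be the family of complete intersection curves of members of $|-mK|$ in general fibers. It is a moving curve on every resolution of $V$, and
\[
0<-K_V\cdot C_\varphi\leq c_d
\]
for a constant $c_d$ depending only on $d$. The {\bf Sarkisov degree} of a divisor $D$, defined on any model, is
\[
\mu_\varphi(D)=(D\cdot C_\varphi)/(-K_V\cdot C_\varphi).
\]

\begin{lem}\label{lem:negative}
Consider finitely many Mori fiber spaces $\varphi$, and set $\K_1=\bigcap\bfk(Z_\varphi)$. Let $Y$ be a smooth model that dominates all of them and maps to a model of $\K_1$. Let $\bar Y$ be the geometric generic fiber of this last map. Then the curves $C_\varphi$ form a negative set on $\bar Y$. In particular, $\bar Y$ has trivial Albanese variety.
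\end{lem}

\begin{proof}
The field $\K_1$ is algebraically closed in $\K$, so $\bar Y$ is irreducible. The general fibers of each $\varphi$ are contracted in the model of $\K_1$. Thus $C_\varphi$ defines a moving curve on $\bar Y$, with the same degrees.

Let $g\colon\bar Y\dashrightarrow Z$ be dominant, with $Z$ smooth, projective, and of positive dimension. Passing to a smooth model of the Stein factorization can only increase $K_Z\cdot C_\varphi$. After blowing up $\bar Y$, we may assume that $g$ is a morphism with connected fibers. A function which is constant along all the $C_\varphi$ lies in $\bigcap(\bfk(Z_\varphi)\otimes_{\K_1}\overline{\K}_1)=\overline{\K}_1$. So some $C_\varphi$ is not contracted by $g$.

Let $Q$ be the pull-back to $\bar Y$ of $-K_V+\varphi^*A$, with $A$ sufficiently ample on $Z_\varphi$. Then $Q$ is big and semi-ample. The divisor $K_{\bar Y}+Q$ is $\Q$-linearly equivalent to an effective divisor and has degree $0$ on $C_\varphi$. Write $Q\sim_\Q Q'+g^*J$, with $(\bar Y,Q')$ klt and $J$ a small ample $\Q$-divisor on $Z$. A multiple of $K_{\bar Y}+Q'$ has a section on the general fiber of $g$, so $K_{\bar Y/Z}+Q'$ is pseudo-effective \cite{BP}. Intersecting with $C_\varphi$ gives $K_Z\cdot C_\varphi\leq-J\cdot C_\varphi<0$.

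The last assertion holds because a resolution of the image of the Albanese map has an effective canonical divisor.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:fibration}}
Take $\delta$ and $\rho$ from Corollary~\ref{cor:count}. Choose a rational number $q>1$ such that
\begin{equation}\label{eq:q}
(q^{d+\rho+2}-1)\,c_d\leq\delta .
\end{equation}

{\bf Step 1.--} Set $L_N=\sum_{|n|\leq N}q^{-|n|}H_n$. The divisors $qL_{N+1}-f^{\pm1}(L_N)$ are semi-ample. By Siu's criterion, $\kappa_nH-H_n$ is big for a sequence $\kappa_n$ of subexponential growth. Hence the limit $\mu(\varphi)=\lim_N\mu_\varphi(L_N)$ exists, and
\begin{equation}\label{eq:tail}
\mu_\varphi(L_N)\leq\mu(\varphi)\leq(1+\eta_N)\,\mu_\varphi(L_N),
\end{equation}
where $\eta_N=\sum_{|n|>N}q^{-|n|}\kappa_n$ tends to $0$ and does not depend on $\varphi$. Moreover $\mu(f^{\pm1}\varphi)\leq q\,\mu(\varphi)$.

Mori fiber spaces exist because $X$ is uniruled. Let $\mu_*$ be the infimum of $\mu$ over all of them. It is positive: if $K+tH$ is big, then $\mu_\varphi(H)\geq1/t$ for all $\varphi$.

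If $t>1/\mu_*$, then $K+tL_N$ is big for large $N$. Otherwise, choose $t'$ rational with $1/\mu_*<t'<t$. The minimal model program for $K+t'L_N$ ends with a terminal Mori fiber space such that $\mu_\varphi(L_N)<1/t'$. For large $N$ this contradicts \eqref{eq:tail}.

\smallskip
{\bf Step 2.--} For $j\geq1$, let $\K(j)$ be the intersection of the fields $\bfk(Z_\varphi)$ over all $\varphi$ with $\mu(\varphi)\leq q^j\mu_*$. These fields form a decreasing sequence. They are algebraically closed in $\K$, of transcendence degree less than $d$. So $\K(j)=\K(j+1)$ for some $j\leq d$. Call this field $\K_1$. Since $f^{\pm1}(\K(j))\supset\K(j+1)$, it is $f$-invariant.

By the same finiteness of transcendence degrees, $\K_1$ is the intersection of finitely many fields $\bfk(Z_\varphi)$ with $\mu(\varphi)\leq q^d\mu_*$. Lemma~\ref{lem:negative} applies to these, and gives assertion (2).

\smallskip
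{\bf Step 3.--} Choose a rational $t_0$ with $1<t_0\mu_*<q$, and put $t_i=q^it_0$ for $0\leq i\leq\rho+1$. Fix $N_0$ such that $K+t_0L_{N_0}$ is big. For $N\geq N_0$, form the sets $S(t_iL_N)$ of \S\ref{par:count} for the function field $\K$ over $\K_1$. Formula \eqref{eq:SM} still holds, with $F$ the generic fiber of a relative minimal model. The construction commutes with the extension of $\K_1$ to $\overline{\K}_1$.

By \eqref{eq:q}, $K+t_{\rho+1}L_N$ has degree at most $\delta$ on the curves $C_\varphi$ chosen in Step 2. Corollary~\ref{cor:count} gives
\[
|S(t_{\rho+1}L_N)\smallsetminus S(t_0L_{N_0})|\leq\rho\qquad\text{for all }N\geq N_0 .
\]
The sets $S(t_iL_N)$ increase with $i$ and with $N$. So $S_i:=S(t_iL_N)$ is independent of $N$ for large $N$, and $S_i=S_{i+1}$ for some $i\leq\rho$. Now
\[
f^{\pm1}\big(S(t_iL_N)\big)=S\big(t_if^{\pm1}(L_N)\big)\subset S(t_{i+1}L_{N+1}).
\]
Thus $S_i$ is $f$-invariant. By \eqref{eq:SM}, it equals $\Hy(F)$ for a normal projective variety $F$ over $\K_1$. \qed

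\section{Construction of invariant polarizations}\label{par:polarized}

In this section $f$ satisfies the hypotheses of Theorem~C. Lemma~\ref{lem:growth} and Proposition~\ref{pro:fibration}, applied repeatedly, give invariant fields
\begin{equation}\label{eq:tower}
\K=\K_0\supset\K_1\supset\cdots\supset\K_\ell\supset\bfk .
\end{equation}
Each is algebraically closed in $\K$, each extension $\K_j/\K_{j+1}$ is as in Proposition~\ref{pro:fibration}, and $\K_\ell$ is the function field of a non-uniruled variety, possibly a point. We prove by descending induction on $j$ that an iterate of $f$ is polarized on $\K_j$.

\subsection{Divisor classes}
Let $F$ be a normal projective variety over $\bfk$ or over one of the $\K_j$. Denote by $\mathsf N(F)$ the space of $\Q$-divisors on $F$, modulo the traces of numerically trivial Cartier divisors of higher models. If $Y\to F$ is a resolution, $\mathsf N(F)$ is the quotient of the N\'eron--Severi space of $Y$ by the classes of the exceptional divisors.

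\begin{lem}\label{lem:NS}
If the function field of $F$ is one of the $\K_j$ and $f$ preserves $\Hy(F)$, then $f$ acts with finite order on $\mathsf N(F)$.
\end{lem}

\begin{proof}
Choose divisors $D_i$ forming a basis of $\mathsf N(F)$, and let $(a_{ij})$ be the matrix of $f$. On $Y$, the independence of the $D_i$ modulo exceptional divisors is witnessed by finitely many intersection numbers. The relations $f(D_i)=\sum a_{ij}D_j$ say that finitely many divisors on $Y$ are numerically trivial. Both facts persist for almost all $s$, as does the invariance of $\Hy(F)$. So $(a_{ij})$ is the matrix of $f_s$ on a subspace of $\mathsf N(F_s)$. Since $f_s$ is periodic, one of its iterates fixes the reductions of all the $D_i$.
\end{proof}

This starts the induction. By \cite[\S 4]{PS}, the non-uniruled field $\K_\ell$ has a quasi-minimal model $F$, which we may take $\Q$-factorial, and any two such models are isomorphic in codimension $1$. So $f$ preserves $\Hy(F)$. By Lemma~\ref{lem:NS}, an iterate of $f$ sends an ample divisor to a numerically equivalent, hence ample, divisor. It identifies their section rings, so it is regular on $F$. This iterate is polarized on $\K_\ell$.

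\subsection{The linear cocycle}
Assume now that $f$ is polarized on a model $B$ of $\K'=\K_{j+1}$. Let $F$ be the model of $\K_j/\K'$ given by Proposition~\ref{pro:fibration}. Its Albanese variety is trivial, so $\mathsf N(F)$ is its group of divisor classes tensored by $\Q$. After replacing $f$ by an iterate, Lemma~\ref{lem:NS} gives a very ample divisor $D$ on $F$ and a function $\phi$ such that $f(D)=D+\dv(\phi)$.

Let $\sV=H^0(F,D)\subset\K_j$, and choose a basis $u_1,\dots,u_r$ of $\sV$ over $\K'$. The formula $\Phi(u)=\phi\,f(u)$ defines a semilinear automorphism of $\sV$. To eliminate scalars, consider the induced automorphism $\Psi$ of
\[
\sW=\mathrm{Sym}^r(\sV)\otimes(\det\sV)^{-1}.
\]
We give $\sW$ the basis induced by the $u_i$. In this basis, the matrix of $\Psi$ has determinant $1$.

For almost all $s$, some iterate of $\Psi_s$ fixes all the basis vectors. Indeed, if $f_s^n$ fixes the functions $u_{i,s}$, then $\Phi_s^n$ multiplies all of them by the same function. This function preserves the finite dimensional space $\sV_s$, so it is algebraic over $\K'_s$. It therefore belongs to $\K'_s$, and the matrix of $\Phi_s^n$ is scalar.

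For a prime divisor $T$ of $B$, let $\OO_T\subset\K'$ be its valuation ring. The {\bf standard lattice} at $T$ is the $\OO_T$-span of the basis of $\sW$.

\begin{lem}\label{lem:lattices}
There is a family of $\OO_T$-lattices $\Lambda_T\subset\sW$, standard for all but finitely many $T$, such that $\Psi(\Lambda_T)=\Lambda_{f(T)}$ for all $T$.
\end{lem}

\begin{proof}
The standard lattices satisfy this relation for all but finitely many $T$. So there are only finitely many $f$-orbits of divisors to treat.

\smallskip
{\bf Finite orbits.--} Replacing $f$ by its first return to $T$, it suffices to find a $\Psi$-invariant lattice when $f(T)=T$.

Let $w$ be a basis vector. In the skew polynomial ring $\K'[t;f]$, let $P$ be the monic polynomial of least degree such that $P(\Psi)w=0$. For almost all $s$, the reduction $P_s$ is the minimal polynomial of $w_s$, the divisor $T_s$ is prime and $f_s$-invariant, and the coefficients of $P$ and $P_s$ have the same orders along $T$ and $T_s$. Since $\Psi_s^nw_s=w_s$ for some $n\geq 1$, Euclidean division gives
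\[
t^n-1=Q\,P_s
\]
with $Q$ monic. The automorphism $f_s$ preserves $\ord_{T_s}$, so the Gauss extension of this valuation to the skew polynomial ring is additive on products. It is non-positive on monic polynomials and vanishes on $t^n-1$. Hence it vanishes on $P_s$, and $P$ has coefficients in $\OO_T$.

Consequently the vectors $\Psi^iw$, for $i\geq0$ and $w$ in the basis, span a lattice $\Lambda_T$ with $\Psi(\Lambda_T)\subset\Lambda_T$. Equality holds because the matrix of $\Psi$ has determinant $1$.

\smallskip
{\bf Infinite orbits.--} Choose the model $X$ of $\K$ so that it maps to $B$. The generic fiber of this map is geometrically integral. Let $\mathcal S$ be an $f$-invariant set of valuations of $\K$ that differs from $\Hy(X)$ by finitely many elements. For all but finitely many $T$, the following hold.
\begin{enumerate}
\item[(a)] There is exactly one $v_T\in\mathcal S$ whose restriction to $\K'$ is a positive multiple of $\ord_T$, and this restriction is $\ord_T$.
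\item[(b)] $\{u\in\sV\,;\ v_T(u)\geq0\}=\bigoplus_i\OO_T\,u_i$.
\end{enumerate}
Indeed, over a dense open subset of $B$ the fibers of $X$ are geometrically integral, and the $u_i$ restrict to linearly independent functions on them.

Property (a) is $f$-invariant. So it holds along the whole of any infinite orbit, and $f(v_T)=v_{f(T)}$ there. The map $\Phi$ sends $\{v_T\geq0\}\cap\sV$ onto $\{v_{f(T)}\geq v_{f(T)}(\phi)\}\cap\sV$, which is homothetic to $\{v_{f(T)}\geq0\}\cap\sV$. By (b), all these modules are lattices. Homothetic lattices of $\sV$ induce the same lattice of $\sW$. The lattices $\Lambda_T$ obtained in this way are equivariant, and by (b) almost all of them are standard.
\end{proof}

\subsection{Conclusion}
The lattices $\Lambda_T$ define a coherent reflexive sheaf $\mathcal E$ on $B$, with generic fiber $\sW$, and $\Psi$ lifts to $\mathcal E$ the action of $f$ on $B$. So $f$ acts regularly on $\PP(\mathcal E)=\mathrm{Proj}\,\mathrm{Sym}(\mathcal E)$ and preserves $\OO(1)$.

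The Veronese map embeds $F$ equivariantly in the generic fiber of $\PP(\mathcal E)$. The normalization of its closure is a model of $\K_j$ on which $f$ is regular. The sum of $\OO(1)$ and of a large multiple of the invariant ample class of $B$ is ample and numerically invariant. Thus $f$ is polarized on $\K_j$. This completes the induction along \eqref{eq:tower}, and proves Theorem~C. \qed

\section{From one transformation to groups}\label{par:groups}

We use two standard facts. First, in a family of birational transformations, degrees can only drop under specialization. Second, a variety over a finite field has finitely many birational transformations of a given degree. Together they show that all reductions of a bounded group are finite. A bounded group also transfixes $\Hy(X)$, by Weil's theorem. So (1) implies (2) in Theorem~A, and (2) clearly implies (3).

Assume (3). This hypothesis is stable when one enlarges $R$ or changes the model. By \cite[\S 5.3]{CC}, we may assume that $\Gamma$ acts by pseudo-automorphisms on a dense open set $\U\subset X$ defined over $R$. We may also assume that $\bfk$ is the algebraic closure of the fraction field $\bfk_0$ of $R$.

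\subsection{Cyclic groups}

\begin{lem}\label{lem:cyclic}
Theorem~A holds for cyclic groups.
\end{lem}

\begin{proof}
On the dense set of maximal ideals given by (3), choose an ultrafilter that contains the traces of all non-empty open sets. The ring $R$ embeds in the ultraproduct of the algebraic closures of the fields $R/\m$. Over this field, with $\sigma=\mathrm{id}$, the generator is residually periodic and preserves $\Hy(\U)$. By Theorem~C, it is bounded.
\end{proof}

So every $\gamma\in\Gamma$ is bounded. Regularize $\gamma$ on a projective model, and let $G_\gamma$ be the Zariski closure of $\langle\gamma\rangle$. It is a commutative algebraic group.

\subsection{Connectedness}
Choose two maximal ideals with finite reductions and distinct residue characteristics. Let $\Gamma_1$ be the intersection of the two kernels of reduction. It has finite index in $\Gamma$.

\begin{lem}\label{lem:connected}
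For every $\gamma\in\Gamma_1$, the group $G_\gamma$ is connected.
\end{lem}

\begin{proof}
We first show that a function $u\in\bfk_0(X)$ with a finite $\gamma$-orbit is fixed by $\gamma$. Let $\m$ be one of the two ideals, $p$ its residue characteristic, and $\OO$ the local ring of the model at the generic point of $X_\m$. Since $\gamma\equiv\mathrm{id}$ modulo $\m\OO$, we have $\gamma^{p^i}\equiv\mathrm{id}$ modulo $\m^{i+1}\OO$ for all $i$.

Write the period of $u$ as $p^an$ with $n$ prime to $p$. Put $\beta=\gamma^{p^a}$, and write $u=x/y$ with $x,y\in\OO$. Choose a multiple $m$ of $n$ with $m\equiv1$ modulo $p^i$. Then $\beta^m$ fixes $u$ and is congruent to $\beta$, so
\[
\beta(x)y-x\beta(y)\in\m^{i+1}\OO .
\]
By Krull's intersection theorem, $\beta(u)=u$. So the period of $u$ is a power of $p$. The second ideal then shows that it is $1$. By linearity, the same conclusion holds in $\bfk(X)=\bfk_0(X)\otimes_{\bfk_0}\bfk$.

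It follows that $G_\gamma$ and $G_\gamma^0$ have the same invariant functions. By Rosenlicht's theorem, the stabilizer of the geometric generic point meets every component of $G_\gamma$. This stabilizer is torsion free, because the torsion points of $G_\gamma$ are defined over $\bfk$ and the action is faithful. In characteristic $0$, a torsion free commutative algebraic group is connected. So $G_\gamma$ is connected.
\end{proof}

\subsection{Generic words}
Let $\gamma_1,\dots,\gamma_r$ generate $\Gamma_1$. The variety $P=G_{\gamma_1}\times\cdots\times G_{\gamma_r}$ is irreducible by Lemma~\ref{lem:connected}. For $t\in P$, let $w(t)\in\Bir(X)$ be the product of the coordinates of $t$. Set
\[
w_N(t_1,\dots,t_N)=w(t_1)\cdots w(t_N).
\]
This is a family of birational transformations parametrized by $P^N$. Every element of $\Gamma_1$ is a member of one of these families. Enlarging $R$, spread out a dense open subset of $P$ to a flat $R$-scheme $\mathcal P$, with geometrically integral fibers, over which $w$ is a family of birational transformations.

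\begin{lem}\label{lem:words}
For every $N$, the generic member of $w_N$ is a bounded pseudo-automorphism of $\U$. Consequently, $w_N$ has finite order at every closed point of the fiber power $\mathcal P^N$.
\end{lem}

\begin{proof}
The points of $P^N$ whose coordinates are powers of the $\gamma_i$ are dense, and at these points $w_N$ belongs to $\Gamma$. If the generic member failed to preserve $\Hy(\U)$, so would all members over a dense open set. Hence it preserves $\Hy(\U)$.

At the same points $w_N$ is bounded, so its reductions have finite order. These reductions give a dense set of closed points of $\mathcal P^N$. By Lemma~\ref{lem:cyclic}, the generic member is bounded.
\end{proof}

It remains to bound the degree of the generic member of $w_N$ independently of $N$.

\subsection{Proof of Theorem~A}
Let $(t_n)_{n\in\Z}$ be independent generic points of $P$. Let $\bfk_\infty$ be an algebraic closure of the field that they generate over $\bfk$. The shift $t_n\mapsto t_{n+1}$ extends to an automorphism $\sigma$ of $\bfk_\infty$ which is trivial on $\bfk$.

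By Hrushovski's theorem on the Frobenius automorphisms \cite{Hr} (see also \cite{SV}), every field with an automorphism embeds equivariantly in an ultraproduct of fields $(\overline{\F}_{p_s},\sigma_s)$, where each $\sigma_s$ is a power of Frobenius. Let $(\bfk^*,\sigma)$ be such an ultraproduct containing $(\bfk_\infty,\sigma)$.

Since $X$ is defined over the fixed field of $\sigma$, this automorphism acts on $\bfk^*(X)$ through the coefficients. Let $f$ be its composition with the action of $w(t_0)$. Then $f$ is a twisted transformation, and it preserves $\Hy(\U)$ by Lemma~\ref{lem:words}. The iterate $f^N$ is the composition of $\sigma^N$ with a product of $N$ transformations $w(t_n)$ with distinct indices. So $\deg(f^N)$ is the degree of the generic member of $w_N$.

For almost all $s$, the point $t_0$ reduces to a point $a\in\mathcal P(\overline{\F}_{p_s})$ lying over a $\sigma_s$-fixed point of $\mathrm{Spec}(R)$. Choose $N\geq1$ with $\sigma_s^N(a)=a$. Then $f_s^N$ is the product of two commuting automorphisms. One is $\sigma_s^N$, which is periodic. The other is the value of $w_N$ at a tuple of conjugates of $a$, and has finite order by Lemma~\ref{lem:words}. Thus $f$ is residually periodic.

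By Theorem~C, the sequence $\deg(f^N)$ is bounded. By specialization, $\Gamma_1$ is bounded. Since it has finite index, $\Gamma$ is bounded too. \qed

\subsection{Proof of Corollary~\ref{cor:closed}}
Let $S'$ be an irreducible component of the closure of the set of parameters with bounded group. Spread out $S'$, $\U$ and the families over a finitely generated ring. The reductions of the bounded members are finite, and they form a dense set of closed points of the model of $S'$. The group at the generic point of $S'$ acts by automorphisms on $\U$, so Theorem~A shows that it is bounded. By specialization, the group is bounded at every point of $S'$. \qed

\section{Open problems}\label{par:open}

\begin{que}
Let $\Gamma$ be a lattice in a simple Lie group of rank $\geq2$. Does every homomorphism from $\Gamma$ to $\Aut(\A^d_{\overline{\F}_p})$ have finite image?
\end{que}

By Theorem~B, a positive answer would imply that every action of $\Gamma$ on $\C^d$ by polynomial automorphisms is bounded, whatever the value of $d$. We do not prove this.

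\begin{que}
Let $f$ be a birational transformation in characteristic $0$. Assume that for almost every $\m$ the reduction of $f$ has finite order, prime to the characteristic of $R/\m$. Is $f$ bounded?
\end{que}

This would be a non-linear version of Di Vizio's theorem. By Theorem~A, it suffices to show that such an $f$ transfixes $\Hy(X)$.

\end{document}
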